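\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\bar{t}}

\title{Describing Polyhedra by Boolean Formulas:\\
A Randomized Algorithm Producing Subquadratic CSG Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every simple polygon can be written as a formula of unions and intersections in which
the halfplane of each edge occurs once. In 1988 Dobkin, Guibas, Hershberger and Snoeyink
showed that the analogous statement for polyhedra is false. Paterson and Yao (1990)
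then proved that a polyhedron with $n$ triangular faces always has a formula with
$O(n^2)$ occurrences of halfspaces bounded by its face planes. Their formula is read off
a binary space partition, and such partitions can require quadratic size even when the
polyhedron is a topological ball. To our knowledge the bound has not been improved since.
Does every polyhedron have a formula of subquadratic size? And is near-linear size
enough for simple polyhedra?

We show that the answer to both questions is yes. A polyhedron of genus~$g$ with $n$
triangular faces has a formula of size $O(n\log^2 n+n\sqrt{g}\log n)$, which can be found
in expected polynomial time. For bounded genus this is optimal up to a factor
$O(\log^2 n)$. For arbitrary polyhedra, including those whose boundary is not a manifold,
we obtain the bound $O(n^{3/2}\log n)$. We use no auxiliary planes and make no
general-position assumption.
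\end{abstract}

\section{Introduction}

Let $P$ be a polyhedron in $\Reals^3$ whose boundary is made up of $n$ triangles, and call
the planes containing these triangles the \emph{face planes} of~$P$. A \emph{literal} is
either of the two closed halfspaces bounded by a face plane. A \emph{formula} is an
expression built from literals by unions and intersections, and its \emph{size} is the
number of occurrences of literals in it. (By De~Morgan's laws, complements and set
differences can be allowed at no cost.) A point is \emph{generic} if it lies on no face plane.
A formula is a \emph{CSG representation} of $P$ if the set that it defines contains the same
generic points as~$P$. Equivalently, it evaluates to exactly $P$ under the regularized
set operations of solid modeling.

Constructive solid geometry (CSG) and boundary representation are the two classical
ways to describe a solid~\cite{Req}. A boundary representation is convenient for drawing
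the solid, while a formula is convenient for classifying points and for combining the solid
with others. Conversion between the two is therefore a basic task, and methods that try to
make the resulting formula short have been developed in solid modeling~\cite{SV}.
The underlying combinatorial question is how large the shortest formula can be, as a function of~$n$.

In the plane the answer is known exactly. Peterson~\cite{Pet} proved that a simple polygon
has a formula in which the inner halfplane of every edge occurs once, and Dobkin, Guibas,
Hershberger and Snoeyink~\cite{DGHS} showed how to find one in $O(n\log n)$ time. They also
proved that formulas of this kind do not always exist in~$\Reals^3$. The first general bound for
polyhedra was $O(n^3)$. Paterson and Yao~\cite{PY90} reduced it to $O(n^2)$ by constructing a
\emph{binary space partition} (BSP) of that size for the faces: a BSP translates into a formula
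with two literals per cut. For axis-parallel faces they later found BSPs of size
$O(n^{3/2})$~\cite{PY92}. We know of no subquadratic bound for general polyhedra, not even
for \emph{simple} ones, whose boundary is a topological sphere. Nor can one come from a
better BSP. A BSP decomposes the polyhedron into convex pieces, and
Chazelle~\cite{Cha} constructed simple polyhedra that need $\Omega(n^2)$ such pieces.

\paragraph{Our contribution.}
We prove that a polyhedron of genus $g$ has a CSG representation of size
\[
O(n\log^2 n+n\sqrt{g}\,\log n);
\]
see Theorem~\ref{thm:main}. In particular, $O(n\log^2 n)$ literals suffice for every simple polyhedron.
A convex polytope with $n$ distinct face planes needs $n$ literals, so this determines the
worst-case size for bounded genus up to a factor $O(\log^2 n)$. Since $g\leq n$, we also get
the bound $O(n^{3/2}\log n)$ regardless of the genus. Theorem~\ref{thm:general} extends
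the latter bound to polyhedra whose boundary is not a manifold.

The algorithm is a small modification of the randomized BSP construction of Paterson
and Yao~\cite{PY90}. After each cut we break the remaining surface into its connected
components, and from then on a component is cut only by the planes of its own faces.
The result is no longer a partition of space, but it still gives a formula.
Most of the work is in showing that this modification removes nearly all fragmentation.

\section{Constructing the formula}
\label{se:construct}

\paragraph{Overview of the method.}
We first show that disjoint surfaces in a convex region can be treated independently:
their formulas can be combined without repeating any of them. This leads to a
cutting procedure in which two triangles interact only as long as they belong to the
same connected piece of the boundary. The intuition for its efficiency is as follows.
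When a fraction $t$ of the triangles has been used for cutting, a typical piece meets
about $1/t$ triangles. The pieces are disjoint connected subsets of a surface of genus~$g$,
so Euler's formula allows only $O(n/t+g/t^2)$ pairs of triangles to share such a piece,
however many pieces there are. Section~\ref{se:analysis} turns this into a proof,
which must also deal with pieces that remain large.

\paragraph{Notation and terminology.}
Until Section~\ref{se:nonmanifold}, $P$ is a compact polyhedral 3-manifold with boundary.
Its boundary $\Sigma$ is a closed orientable surface, given as a simplicial complex with $n$
triangles and $3n/2$ edges. We allow $\Sigma$ to be disconnected, and $g$ denotes the sum of the
genera of its components. Triangles and edges are closed sets.
We write $h_T$ for the plane of a triangle~$T$; different triangles may have the same plane.
The constants $\emptyset$ and $\Reals^3$ count as formulas of size zero. They can be eliminated
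from the final formula without increasing its size.

A \emph{cell} is a nonempty intersection of open halfspaces bounded by face planes;
this includes $\Reals^3$ itself. A \emph{patch} is a pair $(C,S)$, where $C$ is a cell and
$S$ is a connected component of $\Sigma\cap C$. The triangles \emph{of} the patch are those that meet~$S$.
For such a triangle $T$ the set $T\cap C$ is convex, and hence contained in~$S$. We call it a
\emph{fragment} of the patch. Similarly, for an edge $e$ meeting~$S$ we call $e\cap C$ a
\emph{seam} of the patch. Since $C$ is open, fragments have positive area and seams have
positive length. We will often use that
\emph{a triangle has at most one fragment in any given patch}.

The \emph{incidence graph} of a patch has a node for each fragment and each seam,
and it joins the seam $e\cap C$ to the fragments of the two triangles that have $e$ as an edge.
This graph is connected. Indeed, $S$ is connected, and two fragments with a common point
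either share a seam or contain a vertex of $\Sigma$ lying in~$C$. In the second case
they are connected through the cycle of triangles around that vertex.

\paragraph{A proposition on combining disjoint surfaces.}
Let $C$ be a cell and let $S$ be a union of components of $\Sigma\cap C$. We say that a set
$U\subseteq C\setminus S$ is \emph{bounded by $S$ in $C$} if its indicator function is locally
constant on $C\setminus S$ and, near every point of~$S$, takes different values on the two
local sides of~$S$. A formula \emph{represents $U$ in $C$} if it agrees with $U$ at all generic
points of~$C$. Its behavior outside $C$ is irrelevant.

If $(C,S)$ is a patch, then $S$ is a connected surface without boundary that is closed in~$C$,
and $C$ is homeomorphic to~$\Reals^3$. By the Jordan--Brouwer separation theorem,
$C\setminus S$ has exactly two components, each bounded by $S$ in~$C$. We call them the
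\emph{sides} of~$S$. Let $L(C,S)$ be the minimum size of a formula representing a side of $S$ in~$C$.
By De~Morgan's laws it does not matter which side we take.
The next proposition is the familiar way of describing a region with nested holes.

\begin{proposition}\label{prop:nest}
Let $(C,S_1),\ldots,(C,S_k)$ be distinct patches, where $k\geq0$, and let $U$ be bounded by
$S_1\cup\cdots\cup S_k$ in~$C$. Then $U$ is represented in $C$ by a formula of size at most
$\sum_i L(C,S_i)$.
\end{proposition}
\begin{proof}
Fix a generic point $o\in C$, and let $U_i$ be the side of $S_i$ that does not contain~$o$.
\begin{quote}
\emph{Claim.} Any two of the sets $U_i$ are disjoint or nested.

\emph{Proof.} Let $i\neq j$. The connected set $S_j$ lies in one side of~$S_i$. Let $V_i$ be the other
side of~$S_i$, and define $V_j$ symmetrically. The set $V_j\cup S_j$ is connected and avoids~$S_i$,
so it lies in the side of $S_i$ different from~$V_i$. In particular $V_i\cap V_j=\emptyset$.
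If $o\notin V_i\cup V_j$, then $U_i=V_i$ and $U_j=V_j$ are disjoint. If $o\in V_i$, then
$U_j=V_j\subset U_i$. The case $o\in V_j$ is symmetric.\hfill$\diamond$
\end{quote}
The sum modulo~2 of the indicator functions of $U,U_1,\ldots,U_k$ extends to a locally constant
function on~$C$, so it is constant. After complementing $U$ if necessary, we may thus assume that
a generic point of $C$ is in $U$ exactly when it is in an odd number of the~$U_i$.

By the claim, the sets $U_i$ form a forest under inclusion. Working from the leaves upwards, define
\[
W_i:=U_i\setminus\bigcup\{W_j : U_j \text{ is a child of } U_i\}.
\]
By induction, $W_i$ consists of the points lying in an odd number of the sets in the subtree of~$U_i$.
Hence $U$ agrees with the union of the $W_i$ over all roots. In the resulting expression each $U_i$
occurs once, and we substitute a shortest formula for it.
\end{proof}

\paragraph{The cutting procedure.}
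Let $T$ be a triangle of a patch $(C,S)$. The plane $h_T$ divides $C$ into two cells $C^+$ and~$C^-$.
To \emph{cut} the patch with $T$ means to replace it by its \emph{children}, which are the patches
$(C^+,S')$ for the components $S'$ of $S\cap C^+$ and the patches $(C^-,S')$ for the components
$S'$ of $S\cap C^-$. The procedure is as follows.
\begin{enumerate}
\item Start with the patches $(\Reals^3,S)$, one for each component $S$ of~$\Sigma$.
\item Process the triangles in uniformly random order. To process $T$, cut every current patch
      that has a fragment of~$T$ with~$T$. Leave all other patches unchanged, even if $h_T$ meets them.
\end{enumerate}
The cells of different current patches may overlap, but their surfaces $S$ are pairwise disjoint.
A processed triangle has no fragments, so no patch is left at the end.

A plane \emph{crosses} a convex set if the set has points strictly on both sides of it.
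When a patch is cut with~$T$, a fragment or seam contained in $h_T$ disappears. One that is crossed
by $h_T$ is \emph{split} in two. Any other gives rise to exactly one fragment or seam of a child.

\begin{lemma}\label{le:size}
If the procedure makes $F$ fragment splits in total, then $P$ has a CSG representation of size at most $2(n+F)$.
\end{lemma}
\begin{proof}
Suppose $(C,S)$ is cut with~$T$, and let $U$ be a side of~$S$. Then $U\cap C^{\pm}$ is bounded by
$S\cap C^{\pm}$ in~$C^{\pm}$. Let $\Phi^{\pm}$ be the formula for it given by
Proposition~\ref{prop:nest}, and let $h_T^{\pm}\supseteq C^{\pm}$ be the two literals of~$h_T$. The formula
$(h_T^+\cap\Phi^+)\cup(h_T^-\cap\Phi^-)$ represents $U$ in~$C$, so
\[
L(C,S)\leq 2+\sum_{\text{children }(C',S')}L(C',S').
\]
The interior of $P$ is bounded by $\Sigma$ in~$\Reals^3$. By induction and a last application of
Proposition~\ref{prop:nest}, it has a formula whose size is at most twice the number of cuts.
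Every cut makes at least one fragment disappear. There are $n$ fragments initially and each split
adds one, so there are at most $n+F$ cuts.
\end{proof}

\section{Bounding the number of splits}
\label{se:analysis}

We first bound the number of seam splits and then use that bound to control the fragment splits.
Both steps rely on two lemmas that involve only the topology of~$\Sigma$.

\paragraph{Clusters.}
Fix a family of patches with pairwise disjoint surfaces, and let $G$ be the disjoint union of their
incidence graphs. Let $Q$ be a set of triangles, and call all their fragments \emph{marked}.
A \emph{$Q$-cluster}, or simply a cluster, is a connected component of the graph obtained from $G$ by
deleting the marked fragments. For a cluster~$K$, let $|K|$ be the number of fragments in it (possibly zero),
and let its \emph{degree} $\deg K$ be the number of marked fragments adjacent to it in~$G$.
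A cluster belongs to a single patch, so these marked fragments come from distinct triangles.
We say that these triangles \emph{border}~$K$.

\begin{lemma}\label{le:euler}
For every set $Q$ of triangles the following holds.
\begin{enumerate}
\item[(i)] The clusters of degree at least~$3$ have total degree at most $6|Q|+12g$.
\item[(ii)] At most $15|Q|+30g$ pairs of triangles border a common cluster of degree at most~$5$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B$ be the simple bipartite graph that joins each cluster to the triangles bordering it.
We show that $B$ embeds in~$\Sigma$. Choose a point in the relative interior of each seam, of each
unmarked fragment, and of each triangle in~$Q$. Join the point of an unmarked fragment to the points
of its seams by line segments. Join the point of a triangle $T\in Q$ in the same way to the points of
all seams, in all patches, that lie on edges of~$T$. The fragments of one triangle are convex and
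pairwise disjoint, so this drawing has no crossings. Contracting each cluster to a point and
deleting loops and repeated edges gives~$B$.

It follows that $B$ embeds in the connected orientable surface of genus~$g$.
By Euler's formula, a simple graph with $v$ vertices on this surface has at most $3v+6g$ edges,
and at most $2v+4g$ edges if it is bipartite~\cite{MT}.

Suppose that there are $c$ clusters of degree at least~3, with total degree~$D$. Then $c\leq D/3$ and
$D\leq 2(|Q|+c)+4g$, which gives~(i). The pairs that border a common cluster of degree~2 form
a graph on $Q$ that is a minor of~$B$, so there are at most $3|Q|+6g$ of them.
A cluster of degree $d\in\{3,4,5\}$ contributes $\binom d2\leq 2d$ pairs.
Together with~(i) this gives~(ii).
\end{proof}

Call a cluster \emph{light} if its degree is at most~3, and \emph{heavy} otherwise.
We now choose $Q$ at random. The argument is in the spirit of Clarkson and Shor~\cite{CS};
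sampling has been combined with Euler's formula before to count pairs of touching curves,
for instance in~\cite{CEM}. The step in part~(i), where one more mark creates a three-way
branching, resembles the trifurcation argument of Burton and Keane~\cite{BK}.

\begin{lemma}\label{le:sample}
Suppose that each triangle having a fragment in the family is put into $Q$ independently
with probability $p\in(0,1)$.
\begin{enumerate}
\item[(i)] The expected number of fragments in heavy clusters is at most $6n+12g/p$.
\item[(ii)] The expected number of pairs of triangles that have fragments in a common light cluster is
      at most $15n/p+30g/p^2$. Here a pair counts once, no matter how many clusters it shares.
\item[(iii)] If $K$ is the cluster containing a given seam, then
      $\Ex\bigl[\,|K|\cdot\mathbf{1}\{K\text{ is light}\}\,\bigr]\leq 4/p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Fix a fragment $\phi$ of a triangle~$T$. Suppose that $\phi$ lies in a heavy $Q$-cluster~$K$, so $T\notin Q$.
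The node $\phi$ has at most three neighbors, and it is the only fragment of $T$ in its patch.
Hence $K-\phi$ consists of at most three $(Q\cup\{T\})$-clusters, each adjacent to~$\phi$.
Each of the four or more triangles bordering $K$ borders one of these clusters. So one of them is bordered by
two triangles of $Q$ as well as by~$T$, and has degree at least~3.
The map $Q\mapsto Q\cup\{T\}$ is injective on sets not containing~$T$, and it multiplies their
probability by $p/(1-p)\geq p$. Therefore
\[
\Pr[\phi\text{ is in a heavy cluster}]\leq
\frac1p\Pr[\phi\text{ is marked and adjacent to a cluster of degree}\geq3].
\]
Now sum over $\phi$, and use Lemma~\ref{le:euler}(i) and $\Ex|Q|\leq pn$.

(ii) Fix distinct triangles $T,T'$, and suppose that they have fragments $\phi,\phi'$ in a light
$Q$-cluster~$K$. Take a simple path from $\phi$ to $\phi'$ in~$K$. It has at least one interior node,
and all its interior nodes lie in a single $(Q\cup\{T,T'\})$-cluster $K'\subset K$. Both $T$ and $T'$
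border~$K'$, and every other triangle bordering $K'$ also borders~$K$. Thus $\deg K'\leq5$. As in~(i),
the probability that $T$ and $T'$ have fragments in a common light cluster is at most $p^{-2}$ times the
probability that they border a common cluster of degree at most~5.
Sum over all pairs and use Lemma~\ref{le:euler}(ii).

(iii) Explore $K$ by a graph search from the given seam, revealing whether a fragment is marked when the search
first reaches it. The fragments reached belong to distinct triangles, so these are independent trials with
success probability~$p$. If $K$ is light, the search ends before the fourth success.
The expected number of trials up to the fourth success is~$4/p$.
\end{proof}

\paragraph{The procedure in continuous time.}
To generate the random order, we give the triangles independent exponentially distributed times with
mean~1, and process each triangle at its time. The sequence of triangles processed so far is then
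a finite Markov chain, in which every unprocessed triangle is processed at rate~1. We write
\[
\bt:=\min(t,1)\qquad\text{and}\qquad t^*:=4\ln n .
\]
For $b<t$, each fragment or seam present at time $t$ is contained in a unique fragment or seam present at time~$b$,
which we call its \emph{ancestor}. By the \emph{clusters for $(b,t]$} we mean the $Q$-clusters of the family
of patches present at time~$b$, where $Q$ consists of their triangles that are processed during $(b,t]$.
Conditioned on the history up to time~$b$, Lemma~\ref{le:sample} applies to these clusters with $p=1-e^{-(t-b)}$.

\begin{observation}\label{ob:cluster}
For every patch present at time~$t$, the ancestors of all its fragments and seams lie in a single cluster for $(b,t]$.
\end{observation}
\noindent
Indeed, the incidence graph of the patch is connected, adjacent nodes have adjacent ancestors, and no triangle
of the patch has been processed.

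We also need the following standard estimate.

\begin{lemma}\label{le:survive}
Let $k\geq1$ be an integer, and for $t\geq a$ let $Z(t)$ be a non-increasing quantity determined by the sequence of triangles
processed up to time~$t$. Suppose that whenever $Z(t)\geq k$, there are $k$ unprocessed triangles such that
processing any one of them next makes $Z$ smaller than~$k$. Then, conditioned on the history up to time~$a$,
we have $\Pr[Z(t)\geq k]\leq e^{-k(t-a)}$.
\end{lemma}
\begin{proof}
The chain leaves the set of states with $Z\geq k$ at rate at least~$k$, and never enters it from outside.
So $\pi(t):=\Pr[Z(t)\geq k]$ satisfies $\pi'(t)\leq-k\pi(t)$.
\end{proof}

A \emph{seam conflict} is a pair $(\sigma,T)$, where $\sigma$ is a seam of a current patch, $T$ is a triangle of
the same patch, and $h_T$ crosses~$\sigma$. A \emph{fragment conflict} $(\phi,T)$ is defined in the same way for
a fragment~$\phi$. Let $X(t)$ and $Y(t)$ be the numbers of seam conflicts and of fragment conflicts at time~$t$.
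Processing $T$ causes exactly one split for each conflict whose second entry is~$T$. Hence the expected numbers
of seam splits and of fragment splits during $(a,b]$ are, respectively,
\begin{equation}\label{eq:rate}
\int_a^b\Ex X(t)\,dt\qquad\text{and}\qquad\int_a^b\Ex Y(t)\,dt .
\end{equation}

\paragraph{Splitting seams.}
The current seams on an edge $e$ are disjoint, and a plane that crosses $e$ meets it in a single point.
So at any time each pair $(e,T)$ gives at most one seam conflict. Moreover, if it gives one at some time, then it
gave one at all earlier times. Thus $X(t)$ is non-increasing and at most $3n^2/2$.

\begin{lemma}\label{le:seams}
For all $t>0$ we have $\Ex X(t)=O\bigl(\min(n^2,\;n/\bt+g/\bt^{\,2})\bigr)$.
\end{lemma}
\begin{proof}
By monotonicity we may assume that $t\leq1$. Put $a:=t/2$, $b:=3t/4$ and $k:=\lceil 12/t\rceil$.
Call a seam present at time $b$ \emph{crowded} if it has at least $2k$ conflicts at that time.
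\begin{quote}
\emph{Claim.} The expected number of conflicts at time $b$ on crowded seams is at most $\Ex X(a)/8$.

\emph{Proof.} Condition on the history up to time~$a$. Fix a conflict present at time~$a$, let $e$ be its edge,
and let $x\in e$ be its crossing point. Fix also one of the two directions along~$e$.
Let $Z$ count the conflicts of the current seam of $e$ containing $x$ whose crossing point is $x$ or lies
beyond $x$ in this direction. If there is no such seam, let $Z:=0$. Then $Z$ is non-increasing.
If $Z\geq k$, take $k$ of the counted conflicts whose crossing points are nearest to~$x$, breaking ties arbitrarily.
Processing the triangle of any of them leaves only strictly nearer conflicts to be counted, and so makes $Z<k$.
By Lemma~\ref{le:survive}, $\Pr[Z(b)\geq k]\leq e^{-kt/4}\leq e^{-3}$.

If the fixed conflict is still present at time $b$ and its seam is crowded, then $Z(b)\geq k$ for one of the two
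directions. This has probability at most $2e^{-3}<1/8$.\hfill$\diamond$
\end{quote}
Consider the clusters for $(b,t]$, for which $p=1-e^{-t/4}\geq t/5$.
Let $(\sigma,T)$ be a conflict at time~$t$, let $\sigma'$ be the ancestor of $\sigma$ at time~$b$,
and let $T'$ be one of the two triangles containing~$\sigma$. Note that $T'\neq T$.
By Observation~\ref{ob:cluster}, some cluster $K$ contains $\sigma'$, the adjacent fragment of~$T'$,
and a fragment of~$T$. There are three cases.

\smallskip\noindent\emph{Case~A: $K$ is light.}
We charge the conflict to the pair $\{T,T'\}$. A pair is charged at most six times, since the conflict is determined
by an edge of one of the two triangles together with the other triangle. By Lemma~\ref{le:sample}(ii), the expected
number of such conflicts is $O(n/t+g/t^2)$.

\smallskip\noindent\emph{Case~B: $K$ is heavy and $\sigma'$ is not crowded.}
We charge the conflict to the fragment of $T'$ in~$K$. A fragment has at most three seams, so it is charged at most
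$6k$ times. By Lemma~\ref{le:sample}(i), the expected number of such conflicts is
$O(k(n+g/t))=O(n/t+g/t^2)$.

\smallskip\noindent\emph{Case~C: $K$ is heavy and $\sigma'$ is crowded.}
By the claim, the expected number of such conflicts is at most $\Ex X(t/2)/8$.

\smallskip
Writing $\beta(t):=n/t+g/t^2$, we conclude that $\Ex X(t)\leq A\beta(t)+\Ex X(t/2)/8$ for all $t\in(0,1]$,
where $A$ is an absolute constant. We have $\beta(t/2)\leq4\beta(t)$, and $X$ is bounded.
Iterating the inequality therefore gives $\Ex X(t)\leq 2A\beta(t)$.
\end{proof}

There are $3n/2$ seams at time~0, and each seam split adds one. By (\ref{eq:rate}), the expected number
of seams at time $t$ is thus $O(n+n^2t)$. Furthermore,
\[
\int_0^1\min(n^2,n/t)\,dt=n(1+\ln n),\qquad \int_0^1\min(n^2,g/t^2)\,dt\leq2n\sqrt g,
\]
and $\Ex X(t)=O(n)$ for $t\geq1$ because $g\leq n$. Hence, at every time $t\leq t^*$, the expected number of seams is at most
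\begin{equation}\label{eq:M}
M:=\frac{3n}2+\int_0^{t^*}\Ex X(t)\,dt=O(n\log n+n\sqrt g).
\end{equation}

\paragraph{Splitting fragments.}
A plane may split a fragment without splitting any of its seams, and it may split many fragments of the same
triangle. To count these splits we first show that the number of fragment conflicts in a patch is not much
larger than $1/\bt$ times its number of fragments.

Choose one point, called a \emph{probe}, in each open 3-dimensional region of the arrangement of all face planes.
On each triangle~$T$, the face planes other than $h_T$ induce an arrangement of lines. Choose one point, called an
\emph{anchor}, in each of its open 2-dimensional regions inside~$T$. There are $O(n^3)$ probes and $O(n^3)$ anchors.
Every fragment contains an anchor, and a split divides the anchors of a fragment into two nonempty sets.
So there are always $O(n^3)$ fragments, $O(n^3)$ fragment splits in total, and $Y(t)=O(n^4)$.

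\begin{lemma}\label{le:patch}
Fix $t>0$ and let $k:=\lceil 13\ln n/\bt\,\rceil$. With probability $1-O(n^{-4})$, every patch present at
time $t$ has at most $48km$ fragment conflicts, where $m$ is its number of fragments.
\end{lemma}
\begin{proof}
Fix an anchor $z$ and two probes $u,v$. If $z$ lies on the surface of a current patch whose cell contains both
$u$ and~$v$, let $Z$ be the number of triangles of that patch whose planes separate $u$ from~$v$.
Otherwise let $Z:=0$. This quantity is non-increasing, and it drops to zero when any of the counted triangles is
processed. By Lemma~\ref{le:survive}, $\Pr[Z(t)\geq k]\leq n^{-13}$. There are $O(n^9)$ triples $(z,u,v)$,
so with probability $1-O(n^{-4})$ we have $Z(t)<k$ for all of them. Assume that this is the case.

Let $(C,S)$ be a patch present at time~$t$, and let $h_1,\ldots,h_m$ be the planes of its triangles, listed with
multiplicity. Every generic point of $C$ lies in the same region of the arrangement as some probe in~$C$.
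Hence any two generic points of $C$ are separated by fewer than $k$ of the~$h_i$.
Call $\{i,j\}$ \emph{active} if $h_i\cap h_j$ is a line that meets~$C$. Every fragment conflict of the patch
gives an active pair, and each pair arises from at most two conflicts. It remains to show that there are at most
$24km$ active pairs, which we do by the technique of Clarkson and Shor~\cite{CS}.

Fix a generic point $u\in C$. For an active pair $\{i,j\}$ choose a point $y\in h_i\cap h_j\cap C$, and choose a
short vector $w$ such that $y+w$ and $y-w$ are generic points of~$C$. Every plane in the list that meets the closed
segment $uy$ separates $u$ from $y+w$ or from $y-w$. So there are fewer than $2k$ such planes.
Now select each index independently with probability $\rho:=1/(2k)$, and let $R$ be the closure of the region
containing $u$ in the arrangement of the selected planes. With probability at least $\rho^2(1-\rho)^{2k}\geq\rho^2/4$,
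the selected indices whose planes meet $uy$ are exactly $i$ and~$j$. In that event $y$ lies in the relative interior of an edge
of~$R$, and this edge determines the pair $\{i,j\}$. A convex polyhedron with $r$ facets, bounded or not,
has at most $3r$ edges. The expected number of edges of $R$ is therefore at most $3\rho m$, and the number
of active pairs is at most $12m/\rho=24km$.
\end{proof}

\begin{lemma}\label{le:fragments}
The expected total number of fragment splits is $O(n\log^2n+n\sqrt g\,\log n)$.
\end{lemma}
\begin{proof}
The probability that some triangle is unprocessed at time $t^*$ is at most~$n^{-3}$.
The splits after time $t^*$ thus contribute $O(1)$ to the expectation.
By (\ref{eq:rate}) it suffices to bound $\int_0^{t^*}\Ex Y(t)\,dt$.

Fix $t\in(0,t^*]$ and let $k=O(\log n/\bt)$ be as in Lemma~\ref{le:patch}.
A patch with $m$ fragments has at most $m(m-1)$ fragment conflicts, and if $m\geq2$ then it has at least $m/2$ seams.
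Let $m(\sigma)$ be the number of fragments in the patch of a seam~$\sigma$. Outside the exceptional event
of Lemma~\ref{le:patch}, which contributes only $O(1)$ to $\Ex Y(t)$, we get
\begin{equation}\label{eq:Y}
Y(t)\leq2\sum_{\sigma}\min\bigl(m(\sigma),48k\bigr),
\end{equation}
where the sum is over the seams present at time~$t$. Put $t_0:=\min(1,\sqrt{g+1}/n)$.

\smallskip\noindent\emph{Case~A: $t\leq t_0$.}
The expected number of terms in (\ref{eq:Y}) is $O(n+n^2t)$, and each term is at most $\min(n,48k)$.
Hence $\Ex Y(t)=O(n\cdot n+n^2t\cdot k)=O(n^2\log n)$.
The integral over this range is $O(n\sqrt{g+1}\,\log n)$.

\smallskip\noindent\emph{Case~B: $t_0<t\leq t^*$.}
Let $b:=t-\bt/2$ and consider the clusters for $(b,t]$, for which $p\geq\bt/4$.
For each seam present at time $b$ that is the ancestor of at least one seam present at time~$t$,
designate one of these descendants as \emph{primary}. We divide the terms of (\ref{eq:Y}) into three groups.
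\begin{itemize}
\item \emph{Seams that are not primary.} Their number is at most the number of seam splits during $(b,t]$.
  Since $b\geq t/2$, this has expectation $O(n+g/\bt)$ by (\ref{eq:rate}) and Lemma~\ref{le:seams}.
  Each term is at most~$48k$.
\item \emph{Primary seams whose ancestor lies in a heavy cluster.} By Observation~\ref{ob:cluster},
  the ancestor is adjacent to a fragment in that cluster. A fragment has at most three seams, so by
  Lemma~\ref{le:sample}(i) the expected number of these terms is $O(n+g/\bt)$. Again each is at most~$48k$.
\item \emph{Primary seams $\sigma$ whose ancestor lies in a light cluster~$K$.} Here $m(\sigma)\leq|K|$
  by Observation~\ref{ob:cluster}. Applying Lemma~\ref{le:sample}(iii) to each seam present at time~$b$,
  we see that the expected sum of these terms is at most $4M/p=O(M/\bt)$.
\end{itemize}
Altogether,
\[
\Ex Y(t)=O\left(\frac{M+n\log n}{\bt}+\frac{g\log n}{\bt^{\,2}}\right).
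\]
We have $\int_{t_0}^{t^*}dt/\bt=O(\log n)$ and $\int_{t_0}^{t^*}dt/\bt^{\,2}=O(n/\sqrt{g+1}+\log n)$.
By (\ref{eq:M}) and $g\leq n$, the integral of $\Ex Y(t)$ over this range is $O(n\log^2n+n\sqrt g\,\log n)$.
\end{proof}

One run of the procedure takes polynomial time. It creates $O(n^3)$ patches, the children of a patch
are found by graph search, and the sides of a patch and their nesting can be read off the arrangement of
the face planes. By Markov's inequality, a run gives a formula of at most twice the expected size with probability
at least~$1/2$. Combining Lemmas~\ref{le:size} and~\ref{le:fragments}, we arrive at the main theorem.

\begin{theorem}\label{thm:main}
Let $P$ be a polyhedron in $\Reals^3$ whose boundary is a closed surface of total genus $g$ consisting of $n$ triangles.
Then $P$ has a CSG representation of size $O(n\log^2n+n\sqrt g\,\log n)$, all of whose literals are
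bounded by face planes of~$P$. Such a representation can be computed in expected polynomial time.
\end{theorem}

\section{Dealing with non-manifold boundaries}
\label{se:nonmanifold}

Now let $P$ be any compact set that is the closure of its interior and whose boundary is a simplicial complex
made up of $n$ triangles. The boundary may touch itself at vertices and along edges. We remove such contacts
by thickening~$P$. This introduces new face planes, so we choose them in such a way that they can afterwards
be replaced by old ones. Probes are defined as in Section~\ref{se:analysis}, with respect to the face planes of~$P$.

\begin{lemma}\label{le:thicken}
There is a polyhedron $P'$, whose boundary is a closed surface consisting of $O(n)$ triangles, such that
\begin{enumerate}
\item[(i)] $P$ and $P'$ contain the same probes, and
\item[(ii)] every face plane of $P'$ can be translated onto a face plane of $P$ without meeting a probe.
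\end{enumerate}
\end{lemma}
\begin{proof}
Near a point $y\in\partial P$, the set $P$ is a union of closed regions of the arrangement formed by the planes of the
triangles containing~$y$. In particular it is locally a cone with apex~$y$. Call $y$ a \emph{corner} if these
planes have no other common point. Every corner is a vertex. If $y$ is not a corner, then the planes share a line,
and locally $P$ is a product $W\times\Reals$ along that line, where $W$ is a union of planar sectors with a common apex.
Consequently $\partial P$ is a manifold except at corners and along \emph{singular segments},
where $W$ consists of two or more sectors that meet only at the apex. A singular segment is a union of edges that
joins two corners and has no corner in its interior. It lies in two distinct face planes, and it meets
other singular segments only at its endpoints.

For each corner choose three face planes $f_1=0$, $f_2=0$, $f_3=0$ that meet only there, where the $f_i$ are
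affine functions, and form the \emph{box} $\{|f_1|,|f_2|,|f_3|\leq\eps\}$. For each singular segment choose two
distinct face planes $f_1=0$, $f_2=0$ containing it. Its \emph{tube} is the part of $\{|f_1|,|f_2|\leq\eps^2\}$
between the planes orthogonal to the segment at its endpoints. Let $P'$ be the union of $P$ with all boxes and tubes.
For sufficiently small $\eps>0$ the boxes are disjoint, each tube meets only the boxes at its two ends, and
the end faces of the tubes, as well as all intersections of two tubes, lie in the interiors of boxes.
Every face plane of $P'$ is then within distance $O(\eps)$ of a parallel face plane of~$P$.
Properties (i) and~(ii) hold for small~$\eps$, because the finitely many probes avoid the face planes of~$P$.

We check that $\partial P'$ is a manifold. Away from the boxes and tubes it coincides with the manifold part of~$\partial P$.
Along a tube and outside the boxes, $P'$ is locally $(W\cup D)\times\Reals$, where $D$ is a parallelogram
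around the apex of~$W$. The set $W\cup D$ is a planar manifold with boundary.
Where the tube enters a box, we add to this product the region on one side of the graph of a piecewise linear
function over the plane of~$W$, and the result is again a manifold with boundary.
Near any other point on the boundary of a box~$B$, radial coordinates around the corner show that $P'$ is
locally $B\cup(A\times[1,\infty))$, where $A=P\cap\partial B$. Away from the singular segments $A$ is a surface with boundary,
so this too is a manifold with boundary.

Finally, a triangle of $P$ meets at most three boxes. Outside the boxes it meets only the $O(1)$ tubes whose
singular segment contains one of its edges or passes through one of its vertices that is not a corner.
So it carries $O(1)$ vertices and edges of~$P'$. All other vertices of $P'$ are vertices of the union of the boxes
and tubes, which has complexity~$O(n)$, and all other edges of $P'$ are pieces of edges of that union.
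Hence $P'$ has $O(n)$ vertices and edges, and its faces can be triangulated with $O(n)$ triangles in total.
\end{proof}

\begin{theorem}\label{thm:general}
Every polyhedron in $\Reals^3$ whose boundary consists of $n$ triangles has a CSG representation of size
$O(n^{3/2}\log n)$, all of whose literals are bounded by its face planes. The boundary need not be a manifold.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:main} to the polyhedron $P'$ of Lemma~\ref{le:thicken}, whose genus is~$O(n)$.
In the resulting formula, translate each literal onto a literal of $P$ as in property~(ii).
This does not change the value of the formula at any probe, so by~(i) the new formula agrees with $P$ at all probes.
Membership in $P$ and the value of the new formula are both constant on each open region of the arrangement of the
face planes of~$P$. Hence they agree at all generic points.
\end{proof}

\section{Concluding remarks}

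We have shown that quadratic size is never necessary for a CSG representation of a polyhedron, and that
near-linear size suffices when the genus is bounded. Thus formulas for simple polyhedra are, in the worst case,
smaller than convex decompositions and BSPs by an almost linear factor.
Several questions remain. We have not shown that the exponent $3/2$ is optimal for large genus,
nor that any logarithmic factor is needed for genus zero.
Our formulas, like those obtained from BSPs, use both sides of the face planes, so the results do not
cover formulas restricted to inner halfspaces. It would also be interesting to construct the formula in
time close to its size, and to find a substitute for Lemma~\ref{le:euler} in higher dimensions.

\begin{thebibliography}{99}

\bibitem{BK}
R.M.~Burton and M.~Keane.
Density and uniqueness in percolation.
\emph{Comm.\ Math.\ Phys.} 121:501--505 (1989).

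\bibitem{CEM}
W.~Cames van Batenburg, L.~Esperet, and T.~M\"uller.
Coloring Jordan regions and curves.
arXiv:1608.08159 (2016).

\bibitem{Cha}
B.~Chazelle.
Convex partitions of polyhedra: A lower bound and worst-case optimal algorithm.
\emph{SIAM J.\ Comput.} 13:488--507 (1984).

\bibitem{CS}
K.L.~Clarkson and P.W.~Shor.
Applications of random sampling in computational geometry, II.
\emph{Discr.\ Comput.\ Geom.} 4:387--421 (1989).

\bibitem{DGHS}
D.~Dobkin, L.~Guibas, J.~Hershberger, and J.~Snoeyink.
An efficient algorithm for finding the CSG representation of a simple polygon.
\emph{Computer Graphics (Proc.\ SIGGRAPH)} 22(4):31--40 (1988).
Journal version in \emph{Algorithmica} 10:1--23 (1993).

\bibitem{MT}
B.~Mohar and C.~Thomassen.
\emph{Graphs on Surfaces.}
Johns Hopkins University Press, 2001.

\bibitem{PY90}
M.S.~Paterson and F.F.~Yao.
Efficient binary space partitions for hidden-surface removal and solid modeling.
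\emph{Discr.\ Comput.\ Geom.} 5:485--503 (1990).

\bibitem{PY92}
M.S.~Paterson and F.F.~Yao.
Optimal binary space partitions for orthogonal objects.
\emph{J.\ Alg.} 13:99--113 (1992).

\bibitem{Pet}
D.P.~Peterson.
Halfspace representation of extrusions, solids of revolution, and pyramids.
Technical report, Sandia National Laboratories, 1984.

\bibitem{Req}
A.A.G.~Requicha.
Representations for rigid solids: Theory, methods, and systems.
\emph{ACM Comput.\ Surv.} 12:437--464 (1980).

\bibitem{SV}
V.~Shapiro and D.L.~Vossler.
Construction and optimization of CSG representations.
\emph{Computer-Aided Design} 23:4--20 (1991).

\end{thebibliography}

\end{document}
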